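\documentclass[a4paper,11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\E{\mathscr{E}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\T{\mathcal{T}}
\def\X{\mathcal{X}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Av}{Av}

\title{Rational points on almost all del Pezzo surfaces of degree one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}\textbf{Keywords:} del Pezzo surfaces of degree 1, rational points, rational elliptic surface,\\ fibers of positive rank, weak approximation\end{center}

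\begin{abstract}
A del Pezzo surface of degree 1 over $\Q$ always has one rational point, the anticanonical base point, and it is not known whether it always has a second. We prove unconditionally that almost all of these surfaces, ordered by height, have infinitely many rational points. The bound for the exceptional set saves a power of the height. For almost all surfaces we also determine the exponent of the height of the smallest point other than the base point, we obtain the growth exponent predicted by Manin's conjecture in a range of heights, and we prove weak approximation to any precision fixed in advance. Zariski density remains open.
\end{abstract}

\section{Introduction}

A del Pezzo surface is a smooth, projective, geometrically integral surface $S$ for which $-K_S$ is ample, and its degree is $K_S^2$. Over $\Q$, the del Pezzo surfaces of degree 1 are the smooth surfaces
\begin{equation}\label{eq:S}
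S_{f,g}\colon\quad y^2=x^3+f(z,w)\,x+g(z,w)
\end{equation}
in $\P(2,3,1,1)$, where $f$ and $g$ are integral binary forms of degrees 4 and 6. Each of them contains the point $\mathcal{O}=(1:1:0:0)$. Blowing up $\mathcal{O}$ turns the projection to $(z:w)$ into an elliptic fibration $\E\to\P^1$.

A conjecture of Colliot-Th\'el\`ene and Sansuc (see \cite{CT}) implies that $S(\Q)$ is Zariski dense, so that infinitely many fibers of $\E$ have positive rank. For a typical pair $(f,g)$, however, the fibration has no nonzero section over $\Q$, and no construction of a rational point other than $\mathcal{O}$ is known. The following much weaker question is therefore also open.

\begin{question}\label{question}
Does a del Pezzo surface of degree 1 over $\Q$ have infinitely many rational points?
\end{question}

In this paper we show that the answer is yes for almost all surfaces. Write $|\varphi|$ for the largest absolute value of a coefficient of a form $\varphi$, and set
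$$\F(A)=\{(f,g)\;:\;|f|\leq A^4,\ |g|\leq A^6\}.$$
The pairs that give a singular surface lie on a hypersurface, so they make up a proportion $O(A^{-4})$ of $\F(A)$.

\begin{theorem}\label{thm:infinite}
Let $0<\eps\leq1$. For all but a proportion $O_\eps(A^{-\eps/400})$ of the pairs $(f,g)\in\F(A)$, at least $A^{2-\eps}$ fibers of $\E$ are elliptic curves of positive rank over $\Q$. In particular, $S_{f,g}(\Q)$ is infinite. The same holds, uniformly in $f$, if $f$ is fixed and only $g$ varies.
\end{theorem}

Taking $f=0$, we obtain the result for the isotrivial surfaces $y^2=x^3+g(z,w)$ as well. For the ordering by $\max(|f|,|g|)$, see Remark \ref{rem:naive}.

The points that we find are essentially as small as possible. Let $N_{f,g}(B)$ be the number of rational points on $S_{f,g}\setminus\{\mathcal{O}\}$ of anticanonical height at most $B$, as defined in Section \ref{sec:surface}. For a surface of Picard rank 1, Manin's conjecture \cite{FMT} predicts linear growth in $B$.

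\begin{theorem}\label{thm:height}
For every $0<\eps\leq 1$ there is a $\delta>0$ with the following property. If $A^{2+\eps}\leq B\leq A^{4-\eps}$, then all but a proportion $O_\eps(A^{-\delta})$ of the pairs in $\F(A)$ satisfy
$$\frac{B}{A^{2+\eps}}\;\leq\; N_{f,g}(B)\;\leq\;\frac{B}{A^{2-\eps}}.$$
With the same bound on the exceptions, the least height of a rational point other than $\mathcal{O}$ lies between $A^{2-\eps}$ and $A^{2+\eps}$.
\end{theorem}

Our last result concerns the position of the points. Let $\Sigma$ be a finite set of places of $\Q$, and fix a metric defining the topology of the compact space $\prod_{v\in\Sigma}\P(2,3,1,1)(\Q_v)$. For $(f,g)\in\F(A)$ we view $\prod_{v\in\Sigma}S_{f,g}(\Q_v)$ inside this space. At the real place we do so through the map $(x:y:z:w)\mapsto(x/A^2:y/A^3:z:w)$, which scales the coefficients of the equation into $[-1,1]$.

\begin{theorem}\label{thm:approx}
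Fix $\Sigma$ and $\eps>0$. The proportion of pairs $(f,g)\in\F(A)$ for which every point of $\prod_{v\in\Sigma}S_{f,g}(\Q_v)$ lies within distance $\eps$ of a point of $S_{f,g}(\Q)$ tends to $1$ as $A\to\infty$.
\end{theorem}

These theorems do not answer Question \ref{question} for any given surface, and they do not prove Zariski density. Theorem \ref{thm:infinite} does show that for almost all $S$, no curve in $|{-nK_S}|$ with $n<A^{2-\eps}$ contains $S(\Q)$. We explain the limit of the method in Remark \ref{rem:limit}.

\begin{remark}
Much more is known in higher degree. For unirationality in degree 2 we refer to \cite{STVA} and the recent preprints \cite{Gao,Shr}. In degree 1, unirationality is known for surfaces with a conic bundle \cite{KM} and for certain surfaces of Picard rank 1 \cite{CLOP}. Zariski density is known under geometric hypotheses, such as the existence of a nodal fiber over a rational point \cite{SvL}, or for special equations when a suitable point exists \cite{DW}. Root numbers give density for many isotrivial surfaces if Tate--Shafarevich groups are finite \cite{VA,Diao}.

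For the full family $\F(A)$, one can apply results on random elliptic curves to a single fiber. The theorem of Bhargava and Skinner \cite{BS} shows in this way that a positive proportion of the surfaces have infinitely many rational points. Since half of all elliptic curves are expected to have rank 0, a single fiber should not give more than one half. Our proof uses no Selmer groups, root numbers or $L$-functions.
\end{remark}

\begin{remark}
Finding rational points on most members of a family by a variance estimate is the method of Br\"udern and Dietmann \cite{BD}, and of Browning, Le Boudec and Sawin \cite{BLS}. The latter paper, which is the closest to ours, proves the Hasse principle for almost all Fano hypersurfaces of dimension at least 3 in projective space, and estimates the smallest point. First moments for those families are computed in \cite{LB}, and with local conditions in \cite{MS}.

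We attach to each fiber a weighted count of points in a region, and view this count as a function of $g$. The functions attached to two fibers are correlated, because the fibers agree modulo the determinant of their parameters. We remove most of this correlation by multiplying each function by a truncated inverse of its local density. This is the classical mollifier device from the study of the zeros of the zeta function. The Gram matrix of the resulting functions, once they are centered, is close to diagonal. No lower bound for a singular series is needed, and this is what gives the power saving.
\end{remark}

The paper is organized as follows. Section \ref{sec:background} contains the background on the surfaces and on binary forms. In Section \ref{sec:one} we count points on one fiber while its constant term runs through an arithmetic progression. In Section \ref{sec:many} we estimate the Gram matrix. We prove Theorems \ref{thm:infinite}, \ref{thm:height} and \ref{thm:approx} in Sections \ref{sec:rank}, \ref{sec:height} and \ref{sec:approx}.

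\section{Background}\label{sec:background}

In this section we fix notation and prove two elementary lemmas. Inside an estimate, $\eps$ denotes an arbitrarily small positive number, on which the implied constant may depend.

\subsection{The elliptic surface}\label{sec:surface}

We represent points of $\P^1(\Q)$ by primitive vectors $t=(z,w)\in\Z^2$, and write $|t|=\max(|z|,|w|)$. The fiber of $\E$ above $t$ is the Weierstrass curve
$$y^2=x^3+f(t)x+g(t).$$
An affine rational point on it has the form $(x/e^2,y/e^3)$, with integers $x,y$ and $e\geq 1$ such that $\gcd(x,e)=1$. The corresponding point of $S_{f,g}$ is $(x:y:ez:ew)$. Every rational point other than $\mathcal{O}$ arises in this way, and its \textsl{anticanonical height} is
$$\max\left(|x|^{1/2},\,|y|^{1/3},\,e|t|\right).$$

\begin{lemma}\label{lem:torsion}
There is an absolute constant $K_0$ such that every affine rational torsion point $(x,y)$ on an elliptic curve $y^2=x^3+Fx+G$ over $\Q$ satisfies $|x|\leq K_0\max(|F|^{1/2},|G|^{1/3})$.
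\end{lemma}
\begin{proof}
By Mazur's theorem \cite{Maz}, the order $n$ of the point is at most 12. The square of the $n$-th division polynomial vanishes at $x$. It lies in $\Z[x,F,G]$, is homogeneous for the weights $1,2,3$, and has leading term $n^2x^{n^2-1}$ \cite[Exercise 3.7]{Sil}. The bound follows.
\end{proof}

\subsection{Binary forms with a prescribed value}

We identify binary forms of degree $k$ with their vectors of coefficients. A \textsl{cube} of side $H$ is a product of $k+1$ closed intervals of length $H$.

\begin{lemma}\label{lem:forms}
Let $t$ be a primitive vector, and let $1\leq k\leq 6$.
\begin{enumerate}[(i)]
\item For every $n\in\Z$ there is an integral form $u_n$ of degree $k$ with $u_n(t)=n$ and $|u_n|\leq k|t|+|n|/|t|^k$.
\item A cube of side $H\geq|t|$ contains $O(H^k/|t|^k)$ integral forms of degree $k$ with a given value at $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
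We may assume $|t|=|z|$. Since $w$ is invertible modulo $z$, we can choose integers $a_0,\ldots,a_{k-1}$ in $[0,|z|)$, one after the other, such that $\sum_{i<k}a_iz^iw^{k-i}\equiv n\bmod z^k$. The equation $\sum_{i\leq k}a_iz^iw^{k-i}=n$ then defines an integer $a_k$ with $|a_k|\leq k|z|+|n|/|z|^k$. This proves (i).

For (ii), translate the set in question by $u_n$ for $0\leq n\leq H|t|^k$. The translates are disjoint, and they lie in a cube of side $O(H)$.
\end{proof}

\section{The case of one fiber}\label{sec:one}

We count solutions of $y^2=x^3+Fx+G$ subject to congruence conditions at finitely many primes. The following definition makes the density of solutions constant at those primes.

\begin{definition}\label{def:triple}
A triple of integers $(M,W,y_0)$ is \textsl{admissible} if
\begin{itemize}
\item $M$ and $W$ are positive and have the same prime factors, which include 2 and 3;
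\item $a=2y_0W/M$ is an integer coprime to $M$;
\item $\kappa=W^2/M$ is an integer divisible by every prime factor of $M$.
\end{itemize}
\end{definition}

For example, $(24,12,1)$ is admissible. For any admissible triple, $W$ divides $M$ and
\begin{equation}\label{eq:square}
(y_0+Wu)^2=y_0^2+M(au+\kappa u^2).
\end{equation}
In this section and the next we fix an admissible triple and a constant $C\geq1$. Implied constants depend only on $M$, $C$ and $\eps$.

\subsection{Local densities}

For $q\geq1$, let $q'$ be the largest divisor of $q$ that is coprime to $M$. For $F,G\in\Z$ we set
$$\nu_q(F,G)=\frac1{q'}\,\#\{(x,y)\bmod q'\;:\;y^2\equiv x^3+Fx+G \bmod q'\}.$$
This is multiplicative in $q$. For a prime $p\geq 5$, the curve has at least $p-2\sqrt p$ smooth affine points modulo $p$. This follows from Hasse's bound if the curve is smooth, and otherwise there are at least $p-2$ such points. By Hensel's lemma, every prime power therefore satisfies
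\begin{equation}\label{eq:lower}
\nu_{p^k}\geq 1-2/\sqrt5>1/10.
\end{equation}

\begin{notation}\label{not:beta}
Let $\mu$ be the M\"obius function. For a real number $R\geq1$ we define
$$\beta_d=\sum_{e\mid d}\frac{\mu(d/e)}{\nu_e},\qquad m=\sum_{d\leq R}\beta_d,\qquad \theta_q=\nu_q\sum_{d\mid q,\ d\leq R}\beta_d .$$
These are functions of $(F,G)$ that are periodic in $G$. For such a function and a fixed $F$, we write $\|\cdot\|_r$ for the $L^r$-norm with respect to the uniform probability measure on a period.
\end{notation}

The function $\beta_d$ is multiplicative in $d$, and $\sum_{d\mid q}\beta_d=1/\nu_q$. The function $m$ is our mollifier.

\begin{lemma}\label{lem:local}
Uniformly in $F$ and $G$, we have
\begin{enumerate}[(i)]
\item $1/\nu_q\ll q^\eps$ and $|m|\ll R^2$;
\item $\|\nu_q\|_4\ll q^\eps$;
\item $\|\theta_q-1\|_2\ll q^\eps R^{-1/20}$.
\end{enumerate}
\end{lemma}
\begin{proof}
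We use repeatedly that a product of bounded factors, one for each prime dividing $q$, is $O(q^\eps)$. By (\ref{eq:lower}) this gives $1/\nu_q\ll q^\eps$ and $|\beta_d|\ll d^\eps$, which proves (i).

Let $q$ be a power of a prime $p\nmid M$, with $q>1$, and set $\alpha_q=\nu_q-\nu_{q/p}$. Write $\psi(n)=\exp(2\pi in/q)$. Orthogonality of characters gives
$$\alpha_q(F,G)=\sum_{c\in(\Z/q\Z)^\times}s(c)\,\psi(-cG),\qquad s(c)=\frac1{q^2}\sum_{y\bmod q}\psi(cy^2)\sum_{x\bmod q}\psi(-cx^3-cFx).$$
The Gauss sum has absolute value $q^{1/2}$. By Hua's estimate \cite[Theorem 7.1]{Vau}, the complete sum modulo $q$ of a cubic polynomial with leading coefficient coprime to $q$ is $O(q^{2/3+\eps})$, hence $O(q^{7/10})$. Thus $s(c)\ll q^{-4/5}$. It follows that $\|\alpha_q\|_\infty\ll q^{1/5}$, and Parseval's identity gives $\|\alpha_q\|_2^2\ll q^{-3/5}$. We conclude that
$$\|\alpha_q\|_4\leq\left(\|\alpha_q\|_\infty^2\|\alpha_q\|_2^2\right)^{1/4}\ll q^{-1/20}.$$
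Summing over the powers of $p$ gives $\|\nu_q\|_4\ll1$. By (\ref{eq:lower}) we also have $|\beta_q|\leq100|\alpha_q|$.

For powers $q>1$ of a prime dividing $M$ we have $\nu_q=1$ and $\beta_q=0$. The Chinese remainder theorem now gives (ii), as well as $\|\beta_d\|_4\ll d^{-1/20+\eps}$ for all $d$. Finally, we have
$$\theta_q-1=-\nu_q\sum_{d\mid q,\ d>R}\beta_d,$$
so (iii) follows from H\"older's inequality and the divisor bound.
\end{proof}

\subsection{Averages over a progression}

Let $\X$ be the set of integers in one residue class $x_0\bmod M$ that lie in an interval of length $X\geq 2M$. We define
$$\omega(F,G)=\frac1{\#\X}\sum_{(x,y)}\frac{2Wy}{M},$$
where the sum runs over the integer solutions of
\begin{equation}\label{eq:solutions}
y^2=x^3+Fx+G,\qquad x\in\X,\qquad y>0,\qquad y\equiv y_0\bmod W.
\end{equation}

\begin{lemma}\label{lem:progression}
Let $F,G$ be integers, and let $\Delta,e,N$ be positive integers such that
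$$\sigma=\frac{eX^{3/2}}N+\frac{e\Delta}X\leq1.$$
Assume that for all $x\in\X$ we have
$$x^3+Fx+G\equiv y_0^2\bmod M,\qquad 0<x^3+Fx+G\leq CX^3-M\Delta N.$$
Then
$$\frac1N\sum_{n=0}^{N-1}\frac{\omega}{\nu_e}(F,G+M\Delta n)=\bigl(1+O(\sigma)\bigr)\,\frac{\nu_\Delta}{\nu_{\gcd(e,\Delta)}}(F,G).$$
\end{lemma}
\begin{proof}
Set $q=\operatorname{lcm}(e,\Delta)$, and write $x=x_0+Mv$ and $y=y_0+Wu$. Let $\phi(u,v)$ be $1/\nu_e(F,y^2-x^3-Fx)$ if $y^2-x^3-Fx\equiv G\bmod M\Delta$, and 0 otherwise. By (\ref{eq:square}), this nonnegative function has period $q$ in both variables. The left-hand side in the lemma equals
$$\frac1{N\,\#\X}\sum_{x\in\X}\ \sum_{y\in I_x}\frac{2Wy}M\,\phi(u,v),$$
where $I_x$ is the interval of positive $y$ with $0\leq y^2-x^3-Fx-G<M\Delta N$.

Fix $x$ and a class of $u$ modulo $q$. Comparing with an integral, we find that the sum of $2Wy/M$ over the corresponding $y\in I_x$ is
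$$\frac{\Delta N}q+O(X^{3/2})=\bigl(1+O(\sigma)\bigr)\frac{\Delta N}q.$$
Each class of $v$ modulo $q$ accounts for $(1+O(\sigma))\#\X/q$ elements of $\X$. Hence the left-hand side equals
\begin{equation}\label{eq:complete}
\bigl(1+O(\sigma)\bigr)\frac{\Delta}{q^2}\sum_{u,v\bmod q}\phi(u,v).
\end{equation}

We claim that for each integer $j$, the congruence
$$y^2\equiv x^3+Fx+G+Mj \bmod Mq$$
has exactly $q\,\nu_q(F,G+Mj)$ solutions $(u,v)$ modulo $q$. For a given $v$, it prescribes $au+\kappa u^2$ modulo $q$. By Definition \ref{def:triple} and Hensel's lemma, this determines a unique $u$ modulo $q/q'$. Modulo $q'$, the substitution $(u,v)\mapsto(y,x)$ is a bijection. So there are $(q/q')\cdot q'\nu_q$ solutions, as claimed. We obtain
$$\sum_{u,v\bmod q}\phi(u,v)=q\sum_{j\bmod q,\ \Delta\mid j}\frac{\nu_q}{\nu_e}(F,G+Mj).$$
By multiplicativity we have $\nu_q/\nu_e=\nu_\Delta/\nu_{\gcd(e,\Delta)}$, and this function has period $\Delta$ in its second variable. The $q/\Delta$ terms of the last sum are therefore equal, and the lemma follows from (\ref{eq:complete}).
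\end{proof}

\section{The case of many fibers}\label{sec:many}

In this section we prove Proposition \ref{prop:main}, which produces all the points in this paper.

\begin{notation}\label{not:setting}
Let $H,T,X,L\geq 2$ be real numbers, with $L$ sufficiently large in terms of $M$ and $C$, such that
\begin{equation}\label{eq:sizes}
LT^2\leq\min(H,X),\qquad LX^{5/2}\leq HT^6.
\end{equation}
Let $\X$ be as in Section \ref{sec:one}, and let $f$ be an integral quartic form. Let $\T$ be a set of at least two pairwise non-proportional primitive vectors $t$ with $T/2\leq|t|\leq T$.

Fix a real sextic form and a residue class of integral sextic forms modulo $M$. For $s>0$, let $\G_s$ be the set of forms in this class that lie in the cube of side $sH$ centered at the real form. We write $\G=\G_1$, and $\Av$ for the average over $g\in\G$. We assume that for all $x\in\X$, $t\in\T$ and $g\in\G_2$ we have
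\begin{equation}\label{eq:hyp}
x^3+f(t)x+g(t)\equiv y_0^2\bmod M,\qquad X^3/C\leq x^3+f(t)x+g(t)\leq CX^3.
\end{equation}
We take $R=L^{1/6}$ in Notation \ref{not:beta}, and for $t\in\T$ we set
$$\omega_t(g)=\omega(f(t),g(t)),\qquad \lambda_t(g)=\omega_t(g)\,m(f(t),g(t))-1.$$
\end{notation}

Note that (\ref{eq:sizes}) implies
\begin{equation}\label{eq:sizes2}
X^{3/2}\leq HT^4/L^2.
\end{equation}
We now estimate the Gram matrix of the functions $\lambda_t$, starting with the entries off the diagonal.

\begin{lemma}\label{lem:offdiagonal}
For distinct $t,t'\in\T$ we have $\Av(\lambda_t\lambda_{t'})\ll X^\eps L^{-1/60}$.
\end{lemma}
\begin{proof}
Set $\Delta=|\det(t,t')|$, so that $1\leq\Delta\leq2T^2$. Expanding the definition of $m$, we can write
$$\omega m-1=\sum_{e\leq R}c_e\,\frac{\omega}{\nu_e}-1,\qquad\text{with}\quad\sum_{e\leq R}|c_e|\leq R^2.$$
To the functions $\Phi=\omega/\nu_e$ and $\Phi=1$ in this expansion we attach $\Phi^*=\nu_\Delta/\nu_{\gcd(e,\Delta)}$ and $\Phi^*=1$, respectively. All of these functions are nonnegative. Choose two functions $\Phi_1,\Phi_2$ from the expansion, and set
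$$\Psi(g)=\Phi_1(f(t),g(t))\,\Phi_2(f(t'),g(t')),\qquad \Psi^*(g)=\Phi_1^*(f(t),g(t))\,\Phi_2^*(f(t'),g(t')).$$
The function $\Psi^*$ depends only on $g$ modulo $\Delta'$, the part of $\Delta$ that is coprime to $M$. Let $\Av^*$ denote the average over all sextic forms modulo $\Delta'$. We claim that
\begin{equation}\label{eq:claim}
\Av\Psi=\bigl(1+O(R/L)\bigr)\Av^*\Psi^*.
\end{equation}

To prove this, we move the values $g(t)$ and $g(t')$ independently. There are integral linear forms $\ell,\ell'$ with $|\ell|,|\ell'|\leq T$ such that
$$\ell(t)=\ell'(t')=\Delta,\qquad\ell(t')=\ell'(t)=0.$$
Set $N=\lfloor HT^4/L\rfloor$. For $0\leq n,n'\leq N$, Lemma \ref{lem:forms}(i) gives quintic forms $u_n,u'_{n'}$ with $u_n(t)=n$ and $u'_{n'}(t')=n'$. The sextic form $h_{n,n'}=M(\ell u_n+\ell'u'_{n'})$ satisfies
$$h_{n,n'}(t)=M\Delta n,\qquad h_{n,n'}(t')=M\Delta n',\qquad |h_{n,n'}|\ll T^2+N/T^4\ll H/L.$$
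Choose $\eta\ll1/L$ such that $|h_{n,n'}|\leq\eta H/2$ for all $n,n'$. As $L$ is large, we have $\eta\leq1/2$. For each of these forms $h$, we have $\G_{1-\eta}+h\subset\G\subset\G_{1+\eta}+h$. Since $\Psi$ is nonnegative, this gives
\begin{equation}\label{eq:sandwich}
\sum_{g\in\G_{1-\eta}}\Psi(g+h)\;\leq\;\sum_{g\in\G}\Psi(g)\;\leq\;\sum_{g\in\G_{1+\eta}}\Psi(g+h).
\end{equation}

We average (\ref{eq:sandwich}) over $0\leq n,n'<N$. For $g\in\G_{1+\eta}$, the average of $\Psi(g+h_{n,n'})$ is the product of an average over $n$ and an average over $n'$. Each factor is either 1 or of the kind treated in Lemma \ref{lem:progression}. The hypotheses of that lemma hold by (\ref{eq:hyp}), since $g$ and $g+h_{N,N}$ lie in $\G_2$. By (\ref{eq:sizes}) and (\ref{eq:sizes2}) we have $\sigma\ll R/L$. So the average equals $(1+O(R/L))\Psi^*(g)$. Finally, since $\Delta\leq2H/L$, each class modulo $\Delta'$ contains $(1+O(1/L))(H/(M\Delta'))^7$ elements of each of the sets $\G_{1-\eta}$, $\G$ and $\G_{1+\eta}$. This proves (\ref{eq:claim}).

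As $t$ and $t'$ are primitive, each of $g(t)$ and $g(t')$ is uniformly distributed modulo $\Delta'$ when $g$ is. By Lemma \ref{lem:local}(i), (ii) and the Cauchy--Schwarz inequality, we have $\Av^*\Psi^*\ll X^\eps$. The error term in (\ref{eq:claim}) is thus $O(X^\eps R/L)$.

It remains to add up the main terms. The function $1/\nu_{\gcd(e,\Delta)}$ is the sum of $\beta_d$ over the common divisors $d$ of $e$ and $\Delta$. By M\"obius inversion, $\sum_{e\mid d}\mu(d/e)/\nu_{\gcd(e,\Delta)}$ equals $\beta_d$ if $d$ divides $\Delta$, and 0 otherwise. It follows that
$$\sum_{e\leq R}c_e\,\frac{\nu_\Delta}{\nu_{\gcd(e,\Delta)}}=\theta_\Delta.$$
We conclude that
$$\Av(\lambda_t\lambda_{t'})=\Av^*\Bigl(\bigl(\theta_\Delta(f(t),g(t))-1\bigr)\bigl(\theta_\Delta(f(t'),g(t'))-1\bigr)\Bigr)+O(X^\eps R^5/L).$$
By Lemma \ref{lem:local}(iii) and the Cauchy--Schwarz inequality, the first term is $O(X^\eps R^{-1/10})$. Since $R=L^{1/6}$, the lemma follows.
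\end{proof}

\begin{lemma}\label{lem:diagonal}
For $t\in\T$ we have $\Av(\omega_t^2)\ll X^{1/2+\eps}$.
\end{lemma}
\begin{proof}
Set $F=f(t)$, and let $r(G)$ be the number of solutions of (\ref{eq:solutions}). Let $J$ be the set of values $g(t)$ with $g\in\G$, which lies in an interval of length $7HT^6$. For $G\in J$, every solution has $y\asymp X^{3/2}$ by (\ref{eq:hyp}), so $\omega(F,G)\ll X^{1/2}r(G)$. Lemma \ref{lem:forms}(ii) gives
$$\Av(\omega_t^2)\ll\frac X{HT^6}\sum_{G\in J}r(G)^2 .$$
For each $x\in\X$ there are $O(1+HT^6/X^{3/2})$ possible values of $y$. Using (\ref{eq:sizes2}), we get $\sum_{G\in J}r(G)\ll HT^6X^{-1/2}$.

Now consider pairs of solutions $(x_1,y_1)$, $(x_2,y_2)$ for the same $G\in J$. They satisfy
$$(y_1-y_2)(y_1+y_2)=(x_1^3+Fx_1)-(x_2^3+Fx_2).$$
If $y_1=y_2$, then the first solution leaves at most three choices for the second. If $y_1\neq y_2$, then both sides are nonzero and $O(X^3)$, so by the divisor bound each pair $(x_1,x_2)$ allows $O(X^\eps)$ pairs $(y_1,y_2)$. Thus
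$$\sum_{G\in J}r(G)^2\ll HT^6X^{-1/2}+X^{2+\eps}\ll HT^6X^{-1/2+\eps},$$
where the last step uses (\ref{eq:sizes}).
\end{proof}

\begin{proposition}\label{prop:main}
In the setting of Notation \ref{not:setting}, all but a proportion
$$O\left(X^\eps\left(L^{-1/60}+\frac{LX^{1/2}}{\#\T}\right)\right)$$
of the forms $g\in\G$ have the following property. The number of $t\in\T$ for which (\ref{eq:solutions}) has a solution with $F=f(t)$ and $G=g(t)$ is $\gg\#\T/(LX^{1/2})$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:local}(i) we have $|m|\ll L^{1/3}$, so Lemma \ref{lem:diagonal} gives $\Av(\lambda_t^2)\ll LX^{1/2+\eps}$. Together with Lemma \ref{lem:offdiagonal}, this yields
$$\Av\left(\Bigl(\frac1{\#\T}\sum_{t\in\T}\lambda_t\Bigr)^2\right)\ll X^\eps\left(L^{-1/60}+\frac{LX^{1/2}}{\#\T}\right).$$
By Chebyshev's inequality, we have $\sum_t(\lambda_t+1)\geq\#\T/2$ outside a set of the stated size. Using the bound for $m$ again, we get $\sum_t\omega_t\gg L^{-1/3}\#\T$.

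By Lemma \ref{lem:diagonal} and Markov's inequality, we have $\sum_t\omega_t^2\leq L^{1/3}X^{1/2}\#\T$ outside a proportion $O(X^\eps L^{-1/3})$ of $\G$. If $g$ satisfies both bounds, then the Cauchy--Schwarz inequality gives
\[\#\{t\in\T:\omega_t(g)>0\}\geq\frac{\left(\sum_t\omega_t\right)^2}{\sum_t\omega_t^2}\gg\frac{\#\T}{LX^{1/2}}.\qedhere\]
\end{proof}

\section{Fibers of positive rank: proof of Theorem \ref{thm:infinite}}\label{sec:rank}

We look for points that are close to the origin of their fiber at the places $2$, $3$ and $\infty$. Such local points exist on every fiber, and the condition at $\infty$ excludes torsion points.

\begin{proposition}\label{prop:rank}
Let $0<\eps\leq1$ and $A^{1+\eps}\leq T\leq A^{3-\eps}$, and let $f$ be an integral quartic form with $|f|\leq A^4$. For all but a proportion $O_\eps(A^{-\eps/200})$ of the integral sextic forms $g$ with $|g|\leq A^6$, there are at least $T/A^{1+\eps}$ smooth fibers that contain a rational point of infinite order whose anticanonical height is $O(AT)$. The last implied constant is absolute.
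\end{proposition}
\begin{proof}
We may assume that $A$ is large in terms of $\eps$. We apply Proposition \ref{prop:main} to the triple $(24,12,1)$ and the quartic form $6^4f$. Let $K$ be a large absolute constant, and set
$$H=2\cdot6^6A^6,\qquad X=KA^2T^2,\qquad L=A^{\eps/2}.$$
Let $\G$ consist of the forms divisible by 24 in the cube of side $H$ centered at 0. Let $\X$ consist of the integers $x\equiv1\bmod24$ in $[X,2X]$. Let $\T$ contain one of $\pm t$ for each primitive $t$ with $T/2\leq|t|\leq T$, so that $\#\T\gg T^2$.

We have $LT^2\leq A^{6-\eps}$ and $L\leq A^2$, and also $LX^{5/2}/(HT^6)\ll LA/T\leq A^{-\eps/2}$. Hence (\ref{eq:sizes}) holds. The congruence in (\ref{eq:hyp}) holds because 24 divides $6^4$. For $x\in\X$, $t\in\T$ and $\tilde g\in\G_2$, we have
$$|6^4f(t)x+\tilde g(t)|\ll X^3/K^2,$$
so for $K$ large the inequalities in (\ref{eq:hyp}) hold with $C=9$.

We have $X\ll A^8$ and $LX^{1/2}/\#\T\ll A^{-\eps/2}$, while $L^{-1/60}=A^{-\eps/120}$. The exceptional proportion in Proposition \ref{prop:main} is therefore $O(A^{-\eps/200})$. The forms $6^6g$ with $|g|\leq A^6$ make up a proportion $\gg1$ of $\G$. So for all but a proportion $O(A^{-\eps/200})$ of these $g$, there are $\gg T/A^{1+\eps/2}$ vectors $t=(z,w)\in\T$ for which the equation
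\begin{equation}\label{eq:scaled}
y^2=x^3+6^4f(t)x+6^6g(t)
\end{equation}
has an integer solution with $x\in\X$. As $x$ is coprime to 6, the point $(x:y:6z:6w)$ of $S_{f,g}$ has height $O(AT)$.

We discard the at most two forms $g$ with $4f^3+27g^2=0$. For the others, at most 12 fibers are singular. The curve (\ref{eq:scaled}) is isomorphic to the fiber above $t$, and we have $x\geq KA^2T^2$, $|f(t)|\leq5A^4T^4$ and $|g(t)|\leq7A^6T^6$. If $K$ is large enough and the fiber is smooth, then the point has infinite order by Lemma \ref{lem:torsion}. For large $A$, this leaves at least $T/A^{1+\eps}$ fibers.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:infinite}}]
Apply Proposition \ref{prop:rank} with $\eps/2$ in place of $\eps$, and with $T=A^{3-\eps/2}$. This gives the statement for fixed $f$, uniformly in $f$. Summing over $f$ gives the statement for $\F(A)$.
\end{proof}

\begin{remark}\label{rem:naive}
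The same proof applies if the surfaces are ordered by $\max(|f|,|g|)\leq D$. Take
$$H=2\cdot6^6D,\qquad T=D^{2/5},\qquad X=KD^{1/2}T^2,\qquad L=D^{1/20}.$$
Then (\ref{eq:sizes}) and (\ref{eq:hyp}) hold, Lemma \ref{lem:torsion} applies as before, and $\#\T/(LX^{1/2})\gg D^{1/10}$. So for some $\delta>0$, all but a proportion $O(D^{-\delta})$ of these surfaces have $\gg D^{1/10}$ fibers of positive rank.
\end{remark}

\begin{remark}\label{rem:limit}
The condition $LT^2\leq H$ allows us to move the values of $g$ at two fibers independently, without leaving the cube. For fixed $A$ it restricts us to finitely many fibers. This is the reason that the method does not give Zariski density.
\end{remark}

\section{Points of bounded height: proof of Theorem \ref{thm:height}}\label{sec:height}

The lower bound will follow from Proposition \ref{prop:rank}. For the upper bound we estimate a first moment.

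\begin{proposition}\label{prop:upper}
For $1\leq B\leq A^4$, the average of $N_{f,g}(B)$ over $\F(A)$ is $O(B^{1+\eps}/A^2)$.
\end{proposition}
\begin{proof}
A point counted by $N_{f,g}(B)$ is given by a primitive vector $t$ and integers $e,x,y$ with $\gcd(x,e)=1$, such that $|t|\leq B$, $1\leq e\leq B$, $|x|\leq B^2$, $|y|\leq B^3$, and
\begin{equation}\label{eq:denominator}
y^2-x^3=e^4(Fx+e^2G),\qquad\text{where } F=f(t),\ G=g(t).
\end{equation}
Fix $t$, $e$ and $x$, and set
$$U=A|t|,\qquad Y=eU,\qquad Z=\max(|x|^{1/2},Y).$$
We have $|F|\leq5U^4$ and $|G|\leq7U^6$. Since $|t|\leq A^4$, Lemma \ref{lem:forms}(ii) shows that each pair of values $(F,G)$ is taken by a proportion $O(U^{-10})$ of $\F(A)$. It remains to count the triples $(y,F,G)$.

From (\ref{eq:denominator}) we get $|y^2-x^3|\leq12Y^4Z^2$. If $|x|\leq5Y^2$, then $|y|\ll Y^3$. Otherwise $x$ is positive and $|y|\asymp Z^3$. In both cases $y$ lies in at most two intervals of length $O(\min(Y^4/Z,B^3))$. Moreover, $y$ is a square root of the unit $x^3$ modulo $e^4$, so it lies in $O(e^\eps)$ classes modulo $e^4$.

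Given $y$, equation (\ref{eq:denominator}) determines $F$ modulo $e^2$. It also confines $F$ to an interval of length $O(e^2U^6/Z^2)$: for $|x|\leq Y^2$ this is the bound on $|F|$, and otherwise it follows from the bound on $|G|$. Finally, $y$ and $F$ determine $G$.

The contribution of $(t,e,x)$ to the average is therefore
\begin{align*}
&\ll\frac{B^\eps}{U^{10}}\left(1+\frac{\min(Y^4/Z,B^3)}{e^4}\right)\left(1+\frac{U^6}{Z^2}\right)\\
&\ll B^\eps\left(\frac1{U^{10}}+\frac1{U^4Z^2}+\frac1{U^6Z}+\min\Bigl(\frac1{Z^3},\frac{B^3}{Y^6}\Bigr)\right).
\end{align*}
Summing over $|x|\leq B^2$, we obtain
$$\ll B^{\eps}\left(\frac{B^2}{U^{10}}+\frac1{U^4}+\frac B{U^6}+\min\Bigl(\frac1Y,\frac{B^5}{Y^6}\Bigr)\right).$$
There are $O(n)$ vectors $t$ with $|t|=n$. Summed over $t$ and over $e\leq B$, the first three terms give $O(B^3/A^{10}+B/A^4+B^2/A^6)$, which is $O(B/A^2)$ since $B\leq A^4$. For the last term we split the sum over $t$ at $|t|=B/(eA)$, and find $O(B/(eA)^2)$. Summing over $e$ finishes the proof.
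\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:height}}]
We may assume that $A$ is large. Let $1\leq B\leq A^4$. By Proposition \ref{prop:upper} and Markov's inequality, we have $N_{f,g}(B)<B/A^{2-\eps}$ outside a proportion $O(A^{-\eps/2})$ of $\F(A)$. This proves the upper bound. For $B=A^{2-\eps}$ it says that no rational point other than $\mathcal O$ has height at most $A^{2-\eps}$.

Now let $A^{2+\eps}\leq B\leq A^{4-\eps}$. We apply Proposition \ref{prop:rank} with $\eps/2$ in place of $\eps$ and with $T=cB/A$, where $c>0$ is a small absolute constant. Outside a proportion $O(A^{-\eps/400})$ of $\F(A)$, it gives at least $cB/A^{2+\eps/2}\geq B/A^{2+\eps}$ points of height at most $B$. For $B=A^{2+\eps}$ this also bounds the least height from above.
\end{proof}

\section{Approximation: proof of Theorem \ref{thm:approx}}\label{sec:approx}

Every surface has the point $\mathcal{O}$ at every place, and projections between the compact spaces involved are uniformly continuous. We may therefore enlarge $\Sigma$, and we assume that it contains $2$, $3$ and $\infty$. Below, $p$ runs over the primes in $\Sigma$.

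Consider the compact space
$$\mathcal{K}=[-1,1]^{12}\times\prod_p\Z_p^{12}$$
with its natural probability measure. We write its elements as $k=(f_v,g_v)_{v\in\Sigma}$, and we set $S_k=\prod_{v\in\Sigma}S_{f_v,g_v}(\Q_v)$. A pair $(f,g)\in\F(A)$ gives the element of $\mathcal K$ with real component $(f/A^4,g/A^6)$ and with $(f,g)$ at each $p$. These elements become equidistributed as $A\to\infty$.

\begin{lemma}\label{lem:onepoint}
Let $k\in\mathcal K$ and $\eps>0$. Let $P=(x_v:y_v:z_v:w_v)_{v\in\Sigma}$ be a point of $S_k$ with $y_v\neq0$ and $(z_v,w_v)\neq(0,0)$ for all $v$. Then $k$ has an open neighborhood $\mathcal U$ such that all but $o(\#\F(A))$ of the pairs $(f,g)\in\F(A)$ with image in $\mathcal U$ have a rational point within distance $\eps$ of $P$.
\end{lemma}
\begin{proof}
Write $t_v=(z_v,w_v)$. We scale the coordinates so that $t_p$ is primitive in $\Z_p^2$ for all $p$, and so that $|t_\infty|=3/4$ and $y_\infty>0$. Choose a positive integer $b$ such that $b^2x_p$ and $b^3y_p$ lie in $\Z_p$ for all $p$. For a large integer $r$, set
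$$W=\prod_pp^r,\qquad M=W\prod_pp^{\operatorname{ord}_p(2b^3y_p)}.$$
By the Chinese remainder theorem there are integral $x_0,y_0,t_0,f_0,g_0$ that are congruent to $b^2x_p,\,b^3y_p,\,t_p,\,f_p,\,g_p$ modulo $M\Z_p$ for all $p$. For $r$ large, the triple $(M,W,y_0)$ is admissible.

Let $0<\rho<1/4$ be small. Let $\mathcal U$ be the set of elements of $\mathcal K$ whose $p$-adic components are congruent to $(f_0,g_0)$ modulo $M$, and whose real component lies in the open cube of side $\rho$ centered at $(f_\infty,g_\infty)$. Fix a form $f$ that occurs in a pair with image in $\mathcal U$. We apply Proposition \ref{prop:main} to $b^4f$, with
$$T=A^2,\qquad L=A^{1/2},\qquad H=\rho\,b^6A^6,\qquad X=\rho\,(bAT)^2,$$
and with the following sets.
\begin{itemize}
\item $\G$ consists of the forms congruent to $b^6g_0$ modulo $M$ in the cube of side $H$ centered at $b^6A^6g_\infty$.
\item $\X$ consists of the integers congruent to $x_0$ modulo $M$ in the interval of length $X$ centered at $(bAT)^2x_\infty$.
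\item $\T$ consists of the primitive vectors $t\equiv t_0\bmod M$ with $|t/T-t_\infty|\leq\rho$.
\end{itemize}
As $t_0$ is primitive modulo $M$, M\"obius inversion gives $\#\T\gg T^2$. Since $H$ and $X$ have order $A^6$, the inequalities (\ref{eq:sizes}) hold for large $A$. The congruence in (\ref{eq:hyp}) follows from the equations satisfied by the $p$-adic components of $P$. For $x\in\X$, $t\in\T$ and $\tilde g\in\G_2$, we have
\begin{equation}\label{eq:real}
x^3+b^4f(t)x+\tilde g(t)=(bAT)^6\bigl(y_\infty^2+O(\rho)\bigr),
\end{equation}
with an implied constant that depends only on $P$. So for small $\rho$, the inequalities in (\ref{eq:hyp}) hold with a constant $C$ that is independent of $A$ and $f$.

We have $LX^{1/2}/\#\T\ll A^{-1/2}$. The exceptional set in Proposition \ref{prop:main} thus has $o(A^{42})$ elements, uniformly in $f$. If $(f,g)$ has image in $\mathcal U$, then $b^6g$ lies in $\G$. Summing over the $O(A^{20})$ forms $f$, we see that all but $o(\#\F(A))$ of these pairs have a rational point $(x:y:bz:bw)$ with
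$$t=(z,w)\in\T,\qquad x\in\X,\qquad y>0,\qquad y\equiv y_0\bmod W.$$
At each $p$, the vector $(x,y,t)$ is congruent to $(b^2x_p,b^3y_p,t_p)$ modulo $p^r$. At the real place, the rescaled point has coordinates $\bigl(x/(bAT)^2,\,y/(bAT)^3,\,t/T\bigr)$. By (\ref{eq:real}), these are within $O(\rho)$ of $(x_\infty,y_\infty,t_\infty)$. If $r$ is large enough and $\rho$ is small enough, the point is therefore within distance $\eps$ of $P$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:approx}}]
Let $\mathcal K^\circ\subset\mathcal K$ be the set where all the surfaces $S_{f_v,g_v}$ are smooth. It is open and has measure 1. Let $k\in\mathcal K^\circ$. On a smooth surface, the $\Q_v$-points of a proper closed subvariety are nowhere dense. The points $P$ allowed in Lemma \ref{lem:onepoint} are therefore dense in $S_k$. As $S_k$ is compact, we can choose finitely many of them such that every point of $S_k$ is within distance $\eps/3$ of one of the chosen points.

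The set of pairs $(k',Q)$ with $Q\in S_{k'}$ is compact. Hence, for $k'$ close to $k$, every point of $S_{k'}$ is within distance $\eps/3$ of $S_k$. We apply Lemma \ref{lem:onepoint}, with $\eps/3$, to each of the chosen points. This gives an open neighborhood $\mathcal U_k$ of $k$ such that all but $o(\#\F(A))$ of the pairs with image in $\mathcal U_k$ have the property in the theorem.

For any $\eta>0$, finitely many of the sets $\mathcal U_k$ cover a compact subset of $\mathcal K^\circ$ of measure at least $1-\eta$. By equidistribution, the proportion of pairs in $\F(A)$ that fail the property is at most $\eta+o(1)$. Since $\eta$ is arbitrary, this finishes the proof.
\end{proof}

\end{document}
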